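\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tr}{\tilde r}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[The KdV approximation on the optimal time scale]{The KdV approximation for water waves and its correction on the optimal time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

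\begin{abstract}
We study gravity waves of amplitude $\ep^2$ and wavelength $\ep^{-1}$ in a canal. The KdV approximation and its first correction are known to be valid for times of order $\ep^{-3}$. We prove that the waves exist for times of order $\ep^{-5}$. For localized data the relative errors of the two approximations on this interval are $O(\delta)$ and $O(\delta^2)$, where $\delta=\ep^2+\ep^5t$. In particular the KdV approximation holds for $t=o(\ep^{-5})$, and this range is optimal. The main tool is a Lipschitz estimate for the KdV flow on the line whose constant grows only linearly in time. It comes from a convexity property of the tau function.
\end{abstract}

\maketitle

\section{Introduction}

A modulation equation is useful only for as long as its solutions stay close to those of the system it replaces. For water waves of amplitude $O(\ep^2)$ and wavelength $O(\ep^{-1})$ the relevant model is the Korteweg--de Vries (KdV) equation. Its validity for times of $O(\ep^{-3})$ was established by Craig \cite{Cr}, Schneider and Wayne \cite{SW} and Bona, Colin and Lannes \cite{BCL}; see also \cite{AL,La}. Wright \cite{Wr} found the first correction and proved that it gains a factor $\ep^2$ in accuracy over the same times.

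The terms which KdV neglects need a time of $O(\ep^{-5})$ to displace a wave by its own length, so one expects the approximation to last much longer than these theorems say. There are two obstacles to a proof. The standard energy estimates do not show that the water wave exists for so long, and the standard error estimates grow exponentially in $\ep^3t$. In this paper we remove both obstacles.

To state the results, let $y(x,t)$ be the elevation of the surface of an ideal, irrotational fluid in a canal of unit depth, with unit gravity. Let $(u,v)$ be the fluid velocity at the surface. Then
\begin{equation}\label{WW}
y_t+uy_x=v,\qquad u_t+uu_x+y_x(1+v_t+uv_x)=0,\qquad v=K(y)u.\tag{WW}
\end{equation}
The last relation means that $u-iv$ extends to an analytic function in the fluid which is real on the bottom. As in \cite{Wr}, the initial data are
\begin{equation}\label{data}
y(x,0)=\ep^2\Theta_y(\ep x),\qquad u(x,0)=\ep^2\Theta_u(\ep x).
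\end{equation}
Put $\beta_\pm=\ep(x\pm t)$ and $T=\ep^3t$, and let
\[
\K_3(f)=f'''+9ff',\qquad \K_5(f)=f^{(5)}+15ff'''+30f'f''+\tfrac{135}{2}f^2f'.
\]
The right and left moving wave trains $U(\beta_-,T)$ and $V(\beta_+,T)$ are governed by
\begin{equation}\label{KdV}
\p_TU=-\tfrac16\K_3(U),\qquad \p_TV=\tfrac16\K_3(V).\tag{KdV}
\end{equation}
The \emph{KdV approximation} of $(y,u)$ is $\ep^2(\bar U+\bar V,\bar U-\bar V)$, where $\bar U,\bar V$ solve \eqref{KdV} with data $\bar U_0=\frac12(\Theta_y+\Theta_u)$ and $\bar V_0=\frac12(\Theta_y-\Theta_u)$.

Our corrected approximation is an explicit expression in two other solutions $U,V$ of \eqref{KdV}. The datum for $U$ is
\begin{equation}\label{U0}
U_0=\bar U_0-\ep^2\Big(\tfrac{17}8\bar U_0^2+\tfrac14\bar U_0\bar V_0+\tfrac18\bar V_0^2+\tfrac7{12}\bar U_0''+\tfrac1{12}\bar V_0''+\bar U_0'\int_0^\beta(\tfrac34\bar U_0+\tfrac14\bar V_0)\Big),
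\end{equation}
and $V_0$ is obtained by exchanging $\bar U_0$ and $\bar V_0$. Define the primitives
\[
\cU=\int_0^{\beta_-}U_0-\int_0^T(\tfrac16U''+\tfrac34U^2)\,dT',\qquad
\cV=\int_0^{\beta_+}V_0+\int_0^T(\tfrac16V''+\tfrac34V^2)\,dT'.
\]
The unidirectional corrections $F,G$ and the counterpropagation correction $P$ are
\begin{align*}
F&=\tfrac94U^2+\tfrac23U''+\tfrac34U'\cU-\tfrac{19}{360}T\K_5(U),\\
G&=\tfrac94V^2+\tfrac23V''+\tfrac34V'\cV+\tfrac{19}{360}T\K_5(V),\\
P&=\tfrac12UV+\tfrac14(U'\cV+V'\cU).
\end{align*}
Finally we set
\begin{equation}\label{psi}
\begin{split}
\psi^y&=\ep^2(U+V)+\ep^4(F+G+P),\\
\psi^u&=\ep^2(U-V)+\ep^4\big(F-G+\tfrac14(U'\cV-V'\cU-U^2+V^2)-\tfrac16(U''-V'')\big).
\end{split}
\end{equation}
Let $H^s(m)$ be the space of $f$ with $(1+x^2)^{m/2}f\in H^s$. Our main result is the following.

\begin{theorem}\label{main}
Fix an integer $N\ge20$ and $C_I>0$. There are $\ep_0,T_0,C_F>0$ with the following property. If $0<\ep<\ep_0$ and $\Theta_y,\Theta_u$ have norm at most $C_I$ in $H^N\cap H^{12}(2)$, then the solution of \eqref{WW}, \eqref{data} exists for $0\le t\le T_0\ep^{-5}$, and for these times
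\begin{align}
\big\|(y,u)-(\psi^y,\psi^u)\big\|_{H^{N-7}}&\le C_F\,\ep^{11/2}(1+\ep^3t)^2,\label{est2}\\
\big\|(y,u)-\ep^2(\bar U+\bar V,\bar U-\bar V)\big\|_{H^{N-7}}&\le C_F\,\ep^{7/2}(1+\ep^3t).\label{est1}
\end{align}
Both estimates hold in $L^\infty$ with an additional factor $\ep^{1/2}$ on the right.
\end{theorem}

The wave itself has size $\ep^{3/2}$ in $H^{N-7}$. Thus the KdV approximation is valid whenever $t=o(\ep^{-5})$. The next result shows that this range cannot be enlarged, and that both estimates are attained at its end.

\begin{proposition}\label{sharp}
Let $\Theta_y(\beta)=\Theta_u(\beta)=\sech^2(\sqrt3\beta/2)$. There is $c>0$ such that, for each sufficiently small $\vartheta>0$ and all $\ep<\ep_0(\vartheta)$, the differences in \eqref{est2} and \eqref{est1} at $t=\vartheta\ep^{-5}$ have $L^2$ norm at least $c\vartheta^2\ep^{3/2}$ and $c\vartheta\ep^{3/2}$, respectively.
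\end{proposition}

\begin{remark}
The main theorem of \cite{Wr} gives an error $C(T_*)\ep^{11/2}$ for $t\le T_*\ep^{-3}$, in Sobolev spaces of order $s>4$. Its hypotheses imply ours with $N=\lfloor s\rfloor+16$. Estimate \eqref{est2} has the same accuracy, with $C(T_*)=C_F(1+T_*)^2$, and it allows $T_*$ to be as large as $T_0\ep^{-2}$. The approximations are written differently. Wright uses Lagrangian coordinates and obtains his corrections from linear inhomogeneous equations. We describe the surface as a graph and put part of the correction into the data \eqref{U0}.
\end{remark}

\begin{remark}
We do not claim that $\ep^{-5}$ is the true lifespan. Nor do we construct an approximation whose relative error tends to zero at $t=\vartheta\ep^{-5}$ with $\vartheta$ fixed.
\end{remark}

Theorem \ref{main} rests on two results, one for each obstacle. Neither needs weighted norms.

\begin{theorem}\label{life}
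Fix an integer $N\ge20$ and $C_I>0$. There are $\ep_0,T_0,C>0$ such that, if $0<\ep<\ep_0$ and $\Theta_y,\Theta_u$ have norm at most $C_I$ in $H^N$, then the solution of \eqref{WW}, \eqref{data} exists for $0\le t\le T_0\ep^{-5}$ and satisfies
\[
\|y(\cdot/\ep,t)\|_{H^N}+\|u(\cdot/\ep,t)\|_{H^{N-1}}\le C\ep^2.
\]
\end{theorem}

\begin{theorem}\label{lip}
Let $\cF_T$ be the flow of either equation in \eqref{KdV}. If $f,g\in H^\infty(\R)$ have norm at most $M$ in $H^6$, then for all $T\in\R$
\[
\|\cF_Tf-\cF_Tg\|_{H^1}\le C(M)(1+|T|)\,\|f-g\|_{W^{5,1}}.
\]
\end{theorem}

Solitons with nearby speeds show that the linear growth is optimal.

Apart from \cite{Wr}, the closest earlier work is that of Bambusi \cite{Ba}. He combines a Hamiltonian normal form with Kodama's transformation \cite{Ko} to reduce the problem to two decoupled equations of the KdV hierarchy. He justifies the reduction for times of $O(\ep^{-3})$ and raises the problem of reaching $O(\ep^{-5})$. The algebra in Section \ref{derivation} is a version of this reduction, and the phase shifts in it are familiar from the formal theory of collisions \cite{SM}. Logarithmic extensions of the KdV time scale were obtained for lattices and for a Boussinesq equation by Khan and Pelinovsky \cite{KP} and by Hong and Jang \cite{HJ1,HJ2}. The cubic lifespan theorem of Harrop-Griffiths, Ifrim and Tataru \cite{HIT} gives existence for times of $O(\ep^{-3})$ for the data \eqref{data}. We use their conformal setting and the modified energy method, together with a tangent angle formulation in the spirit of \cite{AM}. We have not been able to consult the recent preprint \cite{FM} on large-time existence, and make no comparison with it. The proof of Theorem \ref{lip} uses Crum's formula \cite{Cru} and the positivity of minors for tridiagonal systems, which goes back to Karlin and McGregor \cite{KM}. We approximate KdV by commuting transformations at a large spectral parameter, in the spirit of Killip and Vi\c{s}an \cite{KV}.

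Section \ref{prelim} fixes notation and collects standard facts. Sections \ref{partI} and \ref{partII} concern the KdV flow alone and prove Theorem \ref{lip}. Theorem \ref{life} is proved in Section \ref{lifespan}. In Section \ref{derivation} we transform the water wave into a pair of perturbed KdV waves, and in Section \ref{errors} we prove Theorem \ref{main} and Proposition \ref{sharp}. The proofs of three lemmas are postponed to Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

We write $\|\cdot\|_s$ for the $H^s$ norm and $O_s(\rho)$ for a function whose $H^s$ norm is at most $C\rho$. Constants never depend on $\ep$ or on time. Put
\[
\mu=\ep^2,\qquad\beta=\ep x,\qquad\tau=\ep t,\qquad T=\mu\tau,
\]
and from now on write $(\mu y,\mu u,\ep^3v)$ in place of $(y,u,v)$. The interval of interest is $0\le\tau\le T_0\mu^{-2}$, where we take $T_0\le1$. With $D=-i\p$, let
\begin{gather*}
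\lambda(k)=\Big(\frac{\tanh k}{k}\Big)^{1/2},\qquad\omega(k)=k\lambda(k),\\
\Lambda=\lambda(\ep D),\qquad\Omega=\Lambda\p,\qquad\T=\Lambda^2\p,\qquad L=\Lambda^{-2},\qquad\A=L-\mu\T\p.
\end{gather*}
The function $\lambda$ is smooth, even and strictly decreasing for $k>0$. The function $\omega$ is odd and increasing, and $\omega(k)=k-\frac16k^3+\frac{19}{360}k^5+O(k^7)$. The operator $\ep\T=i\tanh(\ep D)$ is bounded.

Map the flat strip conformally onto the fluid, and let $\alpha$ be the resulting parameter on the surface, scaled like $\beta$. Here and in Section \ref{lifespan}, primes and multipliers refer to $\alpha$. The material derivative has the form $D_\tau=\p_\tau+\mu b\p_\alpha$ for a real function $b$. The Cauchy--Riemann equations give
\begin{equation}\label{CR}
J:=\beta'=1+\mu Ly,\qquad v=-\T u,
\end{equation}
and \eqref{WW} becomes
\begin{equation}\label{conf}
D_\tau\beta=\mu u,\qquad D_\tau y=v,\qquad D_\tau u=-ay',\qquad\text{where } aJ=1+\mu^2D_\tau v.
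\end{equation}
If $\phi$ is the scaled velocity potential on the surface, then $\phi'=Ju+\mu^2y'v$, and the energy
\begin{equation}\label{energy}
\int y^2J\,d\alpha+\|\Lambda\phi'\|_0^2
\end{equation}
is conserved.

For fixed $\ep$ we use the local theory in \cite[Theorem 1]{HIT}. The problem is locally well-posed and higher regularity persists. The continuation criterion given there is met as long as $J\ge1/2$ and
\begin{equation}\label{boot}
\|y\|_N+\|\Lambda u\|_N\le M
\end{equation}
for some $M$. By mollification and continuous dependence it suffices to prove our estimates for data in $H^\infty$, which we assume from now on. For small $\ep$ the initial conformal map is close to the identity \cite[Section 2]{HIT}. Hence \eqref{CR}, the chain rule and induction on the number of derivatives give \eqref{boot} at $\tau=0$, with a constant depending only on $C_I$ and $N$. Conversely, under \eqref{boot} the Sobolev norms of order at most $N$ in $\alpha$ and in $\beta$ are equivalent.

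System \eqref{conf} loses half a derivative at top order, so we need a second set of unknowns. With $z=\beta+i\ep^3y$, define real functions $\theta,p,\tilde p$ by
\[
\theta=\ep^{-3}\arg z',\qquad p+i\ep\tilde p=(u'+i\ep v')/z'.
\]
By \eqref{conf}, $D_\tau z=\mu(u+i\ep v)$ and $D_\tau(u+i\ep v)=i\ep^{-3}(az'-1)$. Differentiating these in $\alpha$ gives the exact equations
\begin{equation}\label{thetap}
D_\tau\theta=\tilde p,\qquad D_\tau p+a\theta'=-\mu p^2+\mu^2\tilde p^2.
\end{equation}

\begin{lemma}\label{coef}
Assume \eqref{boot}, let $\ep<\ep_0(M)$, and put $S(f,g)=fg+\mu\T(f\T g)$. After a time dependent translation of $\alpha$ we have $\|b-2u\|_{L^\infty}\le C\mu$ and
\begin{gather*}
b'=2u'+O_{N-2}(\mu),\qquad a=1-\mu\A y+O_{N-1}(\mu^2),\qquad a_\tau=\mu\A\T u+O_1(\mu^2),\\
\theta=y'+O_{N-1}(\mu),\qquad\Lambda p=\Lambda u'+O_{N-1}(\mu),\qquad\tilde p=-\T p-2\mu S(y',u')+O_{N-1}(\mu^2).
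\end{gather*}
\end{lemma}
\begin{proof}See Section \ref{proofs}.\end{proof}

The next two facts follow from the mean value theorem and Young's inequality on the Fourier side.

\begin{fact}\label{comm}
The following hold uniformly in $\ep$.
\begin{enumerate}
\item[(a)] If $m$ is Lipschitz and $s\ge0$, then $\|[m(D),f]g\|_s\le C\|f'\|_{\max(s,1)}\|g\|_s$.
\item[(b)] If $|m|+|\xi m'|\le C$, and $s=0$ or $s\ge2$, then $\|[m(D),f]g'\|_s\le C\|f'\|_{\max(s-1,1)}\|g\|_s$.
\item[(c)] For $n\ge3$, $\|\Lambda(fg)\|_n\le C\|\Lambda f\|_n\|\Lambda g\|_n$ and $\|[\Lambda\p^n,f]g'\|_0\le C\|f'\|_{n-1}\|\Lambda g\|_n$.
\item[(d)] $\|[\Lambda,f]g'\|_{N-2}\le C\mu\|\Lambda f\|_N\|\Lambda g\|_N$.
\end{enumerate}
\end{fact}
For (d) one uses $|\lambda(k)-\lambda(k')|\le C|k-k'|\,\omega(|k|+|k'|)$.

\begin{fact}\label{multi}
Let $\xi_1+\dots+\xi_d=0$ with $d\ge3$, and order the frequencies as $|\xi_{(1)}|\ge|\xi_{(2)}|\ge\cdots$. A $d$-linear form with symbol $O(\jp{\xi_{(1)}}^{2N}\jp{\xi_{(3)}}^2)$ is bounded on $H^N$. If $h$ is odd and $|h'(\xi)|\le|\xi|^j$, then
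\[
\Big|h(\xi_{(1)})+h(\xi_{(2)})\Big|+\sum_{i\ge3}|h(\xi_{(i)})|\le C|\xi_{(1)}|^j|\xi_{(3)}|.
\]
\end{fact}

Finally we recall the classical structure of KdV; see \cite{KMGZ,Lax,ZF}.

\begin{fact}\label{hier}
The vector fields $\K_3,\K_5$ and $\K_7(f)=f^{(7)}+(\text{nonlinear terms})$ of the KdV hierarchy commute. They have common conserved quantities $I_k=\int\rho_k$, $k\ge0$, with polynomial fluxes. Here $\rho_k(f)-(\p^kf)^2$ is a sum of monomials in $f,\dots,\p^{k-1}f$ of degrees $d\ge3$, and a monomial of degree $d$ carries $2k+4-2d$ derivatives. For rapidly decaying $f$, the $I_k$ are determined by the transmission coefficient of $-\p^2-\frac32f$.
\end{fact}

The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{coerc}
I_k(f)\ge\tfrac12\|\p^kf\|_0^2-C(k,\|f\|_0).
\end{equation}
In particular KdV solutions are bounded in $H^k$ for all time, in terms of the $H^k$ norm of their data.

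\section{The KdV flow Part I: Convexity}\label{partI}

In this section and the next, $x$ and $t$ are the variables of the normalized equation
\begin{equation}\label{q}
q_t=q_{xxx}-6qq_x.
\end{equation}
It is obtained from \eqref{KdV} by setting $q=-\frac32U$, $t=-T/6$, or $q=-\frac32V$, $t=T/6$. It is invariant under $(x,t)\mapsto(-x,-t)$, so we may take $t>0$. If $q$ is the solution with datum $g$, put
\[
\Gamma_x(g)=\int_0^t\Big(q_x(x,s)+3\int_x^\infty q(z,s)^2\,dz\Big)ds.
\]
Then $\p_x^2\Gamma_x(g)=q(x,t)-g(x)$. Thus $-\Gamma_x/2$ is the increment in time of the logarithm of the tau function.

\begin{proposition}\label{convex}
For each $t>0$ and $x\in\R$, the functional $g\mapsto6t\|g\|_0^2-\Gamma_x(g)$ is convex on $C_c^\infty(\R)$.
\end{proposition}

We first prove a discrete analogue. Fix $R$, and consider smooth $q$ which vanish for $x\ge R$ and are $O(e^{-|x|})$ together with each derivative. If $\kappa$ is large in terms of $\|q\|_{10}$, the equation
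\begin{equation}\label{ric}
2\kappa f-f'+f^2=q,\qquad\text{that is,}\qquad f(x)=\int_x^\infty e^{-2\kappa(z-x)}(q-f^2)(z)\,dz,
\end{equation}
has a solution $f=O_{10}(1/\kappa)$, by contraction. It has the same support and decay properties as $q$. The Darboux transform of $q$ is $q+2f'$. We have
\[
(\p+\kappa+f)(-\p^2+q)=(-\p^2+q+2f')(\p+\kappa+f).
\]
Since $f\to0$ at both ends of the line, the two potentials have the same transmission coefficient. Hence they have the same conserved quantities. By \eqref{coerc} we may therefore iterate,
\[
q_{j+1}=q_j+2f_j',
\]
with a fixed large $\kappa$, and $\|q_j\|_{10}$ is bounded independently of $j$ and $\kappa$.

\begin{lemma}\label{discrete}
Let $g$ range over a line segment in $C_c^\infty(-R,R)$, let $\kappa$ be large, and put $q_0=\kappa^2(e^{g/\kappa^2}-1)$. For every $n\ge1$ and $x<R$, the quantity $\sum_{j<n}\int_x^\infty f_j$ is a convex function of $g$.
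\end{lemma}

\begin{proof}
Put $Q=\kappa^2+q_0=\kappa^2e^{g/\kappa^2}$. Let $\psi(x,\zeta)=\sum_j\zeta^j\psi_j(x)$ solve $\psi''=(Q+\zeta)\psi$, with $\psi=\exp(-\sqrt{\kappa^2+\zeta}\,(x-R))$ for $x\ge R$. Then $\psi_0$ is a constant multiple of $\exp(-\kappa x+\int_x^\infty f_0)$. With $B=\p+\kappa+f_0$ we have $B\psi_0=0$, and the Wronskians satisfy
\[
\operatorname{Wr}(\psi_0,\dots,\psi_{n-1})=\psi_0\operatorname{Wr}(B\psi_1,\dots,B\psi_{n-1}).
\]
The series $\zeta^{-1}B\psi$ solves the same problem as $\psi$ with $q_1$ in place of $q_0$, up to the factor $(\kappa-\sqrt{\kappa^2+\zeta})/\zeta$. This factor does not vanish at $\zeta=0$. By induction we obtain Crum's formula
\begin{equation}\label{crum}
|\operatorname{Wr}(\psi_0,\dots,\psi_{n-1})|=c\,\exp\Big(-n\kappa x+\sum_{j<n}\int_x^\infty f_j\Big),
\end{equation}
where $c>0$ does not depend on $g$.

Regard $e_{2k}=\zeta^k\psi$ and $e_{2k+1}=-\zeta^k\psi'$ as vectors in $\R[\zeta]/(\zeta^n)$, with basis $1,\dots,\zeta^{n-1}$. Then $e_{2n}=0$ and
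\begin{equation}\label{tri}
-e_{2k}'=e_{2k+1},\qquad-e_{2k+1}'=Qe_{2k}+e_{2k+2}.
\end{equation}
For $I=\{i_1<\dots<i_n\}\subset\{0,\dots,2n-1\}$ let $m_I=\det(e_{i_1},\dots,e_{i_n})$. By \eqref{tri}, $(-\p)^j\psi$ equals $e_j$ plus a combination of $e_0,\dots,e_{j-1}$. So $m_{\{0,\dots,n-1\}}$ is the Wronskian in \eqref{crum}, up to sign.

Differentiating $m_I$ replaces one index by a neighboring one. This either repeats an index or preserves the order, so no change of sign occurs. The vector $m=(m_I)$ therefore satisfies
\begin{equation}\label{minors}
-m'=(A_0+Q(x)A_1)m,
\end{equation}
where $A_0,A_1$ are constant matrices with nonnegative entries.

We claim that $m(R)\ge0$. Solve the equation for $\psi$ on $[R,R+\ell]$, where $Q=\kappa^2$, starting instead from $(\psi,-\psi')=(1,0)$ at $R+\ell$. At that point one minor equals $1$ and the others vanish. By \eqref{minors} all minors are nonnegative at $R$. There $(\psi,-\psi')=(\cosh\ell\nu,\nu\sinh\ell\nu)$ with $\nu=\sqrt{\kappa^2+\zeta}$. Division by the series $\cosh\ell\nu$ multiplies every minor by $(\cosh\ell\kappa)^{-n}$. Letting $\ell\to\infty$ we reach the data $(1,\nu)$, which proves the claim.

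Now iterate \eqref{minors}:
\[
m(x)=\sum_{k\ge0}\int_{x<z_1<\dots<z_k<R}(A_0+Q(z_1)A_1)\cdots(A_0+Q(z_k)A_1)\,m(R)\,dz.
\]
Each component is a superposition, with nonnegative weights independent of $g$, of exponentials of linear functionals of $g$. It is log-convex by H\"older's inequality. The lemma follows from \eqref{crum}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
Let $h=1/\kappa$ and choose $\kappa$ so that $nh^3=12t$. We let $n\to\infty$. From \eqref{ric},
\begin{equation}\label{fexp}
f=\tfrac h2q+\tfrac{h^2}4q'+\tfrac{h^3}8(q''-q^2)+O_2(h^4).
\end{equation}
The translates $\tilde q_j=q_j(\cdot-jh)$ therefore satisfy
\[
\tilde q_{j+1}-\tilde q_j=\tfrac{h^3}{12}(\tilde q_j'''-6\tilde q_j\tilde q_j')+O_0(h^4).
\]
Their piecewise linear interpolant in time, with step $h^3/12$, is bounded in $H^{10}$ and solves \eqref{q} up to $O_0(h)$. By the $L^2$ energy estimate for differences and interpolation, it converges in $C([0,t];H^2)$ to the solution with datum $g$.

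Put $\mathcal G(q,x)=\int_x^\infty(z-x)q(z)\,dz$, so that $\mathcal G(q+2f',x)=\mathcal G(q,x)-2\int_x^\infty f$. Let $x_1=x-h$. Taylor's formula and \eqref{ric} give
\begin{align*}
\mathcal G(q,x_1)-\mathcal G(q,x)&=h\int_{x_1}^\infty q-\tfrac{h^2}2q(x_1)-\tfrac{h^3}6q'(x_1)+O(h^4),\\
2\int_{x_1}^\infty f&=h\int_{x_1}^\infty q-hf(x_1)-h\int_{x_1}^\infty f^2.
\end{align*}
Subtract these, take $q=\tilde q_j$ and use \eqref{fexp}. We find
\[
\mathcal G(\tilde q_{j+1},x)-\mathcal G(\tilde q_j,x)=\tfrac{h^3}{12}\Big(\tilde q_j'(x)+3\int_x^\infty\tilde q_j^2\Big)+O(h^4),
\]
uniformly in $j$. Hence $\mathcal G(\tilde q_n,x)-\mathcal G(q_0,x)\to\Gamma_x(g)$. On the other hand,
\[
2\sum_{j<n}\int_{x-nh}^\infty f_j=\big[\mathcal G(q_0,x-nh)-\mathcal G(q_0,x)\big]-\big[\mathcal G(\tilde q_n,x)-\mathcal G(q_0,x)\big].
\]
The left side is convex in $g$ by Lemma \ref{discrete}. Since $nh=12t\kappa^2$ and $q_0=g+g^2/(2\kappa^2)+O(\kappa^{-4})$, the first bracket equals a linear functional of $g$ plus $6t\|g\|_0^2+o(1)$. Thus $6t\|g\|_0^2-\Gamma_x(g)$ is a pointwise limit of convex functions on each segment.
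\end{proof}

\section{The KdV flow Part II: Linear growth of perturbations}\label{partII}

A bounded convex function is Lipschitz on smaller balls. This gives a weak form of Theorem \ref{lip}.

\begin{lemma}\label{weak}
Let $q,\tilde q$ solve \eqref{q} with data $g,\tilde g\in H^\infty$ of $L^2$ norm at most $M$. For $\varphi\in C_c^\infty$ and $t\in\R$,
\[
\Big|\int\varphi\,\big[(q(t)-g)-(\tilde q(t)-\tilde g)\big]\Big|\le C(M)\,|t|\,\big(\|\varphi''\|_{L^1}+\|\varphi'''\|_0\big)\|g-\tilde g\|_0.
\]
\end{lemma}

\begin{proof}
We may assume that $t>0$, $M\ge1$ and, by density, $g,\tilde g\in C_c^\infty$. Let $\nu$ be the positive or the negative part of $\varphi''$, and put $\Gamma_\nu=\int\nu(x)\Gamma_x\,dx$. Conservation of the $L^2$ norm gives
\[
|\Gamma_\nu(g)|\le t\big(\|\nu'\|_0\|g\|_0+3\|\nu\|_{L^1}\|g\|_0^2\big).
\]
By Proposition \ref{convex}, $6t\|\nu\|_{L^1}\|g\|_0^2-\Gamma_\nu(g)$ is convex. A convex function of modulus at most $B$ on a ball of radius $2M$ has Lipschitz constant at most $2B/M$ on the concentric ball of radius $M$. So $\Gamma_\nu$ has Lipschitz constant $C(M)t(\|\nu\|_{L^1}+\|\nu'\|_0)$ there. It remains to note that $\int\varphi\,(q(t)-g)=\int\varphi''(x)\Gamma_x(g)\,dx$.
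\end{proof}

Let $q$ be an $H^\infty$ solution of \eqref{q}, and let $\mathcal S(t,s)$ be the propagator of the linearized equation $w_t=\mathcal Lw:=w'''-6(qw)'$.

\begin{proposition}\label{linear}
For $w_0\in H^\infty$, with $C$ depending only on $\|q(0)\|_6$,
\[
\|\mathcal S(t,s)w_0\|_1\le C\jp{t-s}\|w_0\|_{W^{5,1}},\qquad\|\mathcal S(t,s)w_0\|_1\le C\jp{t-s}^2\|w_0\|_6.
\]
\end{proposition}

\begin{proof}
Let $\varphi$ solve the adjoint equation $\varphi_t=\varphi'''-6q\varphi'$ with $\varphi(s)=\varphi_0\in C_c^\infty$. Then $\int\varphi w$ is constant for each linearized solution $w$. Apply Lemma \ref{weak} to the flow from time $t$ to time $s$, and differentiate with respect to the datum. By duality,
\begin{equation}\label{adj}
\|\varphi(t)-\varphi_0\|_0\le C|t-s|\,\|\varphi_0''\|_{W^{2,1}}.
\end{equation}
Also $\varphi'$ solves the linearized equation. Given $w_0\in H^\infty\cap W^{3,1}$, take $\varphi_0=\chi(x/R)\int_{-\infty}^xw_0$, where $\chi\in C_c^\infty$ equals $1$ near $0$, and let $R\to\infty$. Then $\varphi_0'\to w_0$ in every $H^k$ and $\varphi_0''\to w_0'$ in $W^{2,1}$. Hence
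\begin{equation}\label{low}
\|\mathcal S(t,s)w_0-w_0\|_{-1}\le C|t-s|\,\|w_0'\|_{W^{2,1}}.
\end{equation}

We must gain two derivatives. Take $s=0$. By the same cutoff we may assume that $w_0=\varphi_0'$ with $\varphi_0\in C_c^\infty$ and $\|w_0\|_{W^{5,1}}\le1$. In particular $|\varphi_0|\le1$. For $0\le s\le1$ put $Z(s)=\mathcal S(t,s)[q'(s)\varphi_0]$. Since $\p_s\mathcal S(t,s)=-\mathcal S(t,s)\mathcal L$,
\[
6\int_0^1Z(s)\,ds=\mathcal S(t,1)\varphi_0-\mathcal S(t,0)\varphi_0+\int_0^1\mathcal S(t,s)[w_0''-6qw_0]\,ds.
\]
Since $q'$ is a linearized solution,
\[
\p_sZ=\mathcal S(t,s)\big[-3q'''w_0-3q''w_0'-q'w_0''+6qq'w_0\big].
\]
By \eqref{low} both right sides are $O_{-1}(\jp t)$. Therefore $Z(0)=O_{-1}(\jp t)$.

The Lenard operator $E=-\p^3+4q\p+2q'$ maps adjoint solutions to linearized solutions. Indeed, direct expansion gives $E_t+E(\p^3-6q\p)=\mathcal LE$. With $w=\varphi'$ we conclude that
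\[
(-w''+4qw+2q'\varphi)(t)=\mathcal S(t,0)[-w_0''+4q(0)w_0]+2Z(0)=O_{-1}(\jp t).
\]
By \eqref{adj} and \eqref{low}, the functions $w$, $qw$ and $q'\varphi$ are also $O_{-1}(\jp t)$. So $w(t)=O_1(\jp t)$, which is the first estimate.

The second follows from the first and the formula
\[
\mathcal S(t,0)w_0=e^{t\p^3}w_0-6\int_0^t\mathcal S(t,s)\big(q(s)e^{s\p^3}w_0\big)'ds,
\]
because a product of two $H^6$ functions lies in $W^{6,1}$.
\end{proof}

Theorem \ref{lip} follows by integrating the first estimate along the segment from $f$ to $g$.

\section{The lifespan}\label{lifespan}

In this section we prove Theorem \ref{life}. We assume \eqref{boot}, take $\ep<\ep_0(M)$, and allow constants to depend on $M$. Define approximate Riemann invariants by
\[
r_\pm=\tfrac12\big(y-\tfrac\mu4y^2\pm\Lambda u\big).
\]

\begin{proposition}\label{modified}
There is a functional $E$ of the solution such that
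\[
E=I_N(r_+)+I_N(r_-)+O(\mu),\qquad\frac{dE}{d\tau}=O(\mu^2).
\]
\end{proposition}

We build $E$ from three pieces: a quasilinear energy at top order, the nonlinear part of $I_N$, and a cubic correction.

\subsection*{The top order energy}
Let $n=N-1$ and $c=\sqrt a$, and put
\[
W_\pm=\tfrac12(c\,\p^n\theta\pm\Lambda\p^np),\qquad E_0=\|W_+\|_0^2+\|W_-\|_0^2=\tfrac12\int a(\p^n\theta)^2+(\Lambda\p^np)^2.
\]
By \eqref{thetap}, Lemma \ref{coef} and Fact \ref{comm}(a),(c),
\begin{equation}\label{W}
W_\pm=\p^Nr_\pm+O_0(\mu),\qquad(\p_\tau+\mu b\p\pm c\,\Omega)W_\pm=O_0(\mu).
\end{equation}
We need the derivative of $E_0$ to one more order. From \eqref{thetap}, after one integration by parts,
\begin{align*}
\frac{dE_0}{d\tau}={}&\int\tfrac12\big(a_\tau+\mu(ab)'\big)(\p^n\theta)^2+a\,\p^n\theta\,\big(\p^n(\tilde p+\T p)-\mu[\p^n,b]\theta'\big)\\
&+\int\Lambda^2\p^np\,\big(a'\p^n\theta-[\p^n,a]\theta'-\mu\p^n(bp'+p^2-\mu\tilde p^2)\big).
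\end{align*}
Each term is controlled by the norms in Lemma \ref{coef}; for the last three use Fact \ref{comm}(c). We may therefore replace every function by its leading part. This gives
\begin{equation}\label{E0}
\frac{dE_0}{d\tau}=\mu\,\cC(r_+,r_-)+O(\mu^2).
\end{equation}
Here $\cC(f_+,f_-)$ is the cubic form obtained by substituting $y=f_++f_-$ and $\Lambda u=f_+-f_-$ in
\begin{equation}\label{C}
\begin{split}
\cC={}&\int(\tfrac12\A\T u+u')(\p^Ny)^2-2\p^Ny\,\big([\p^n,u]y''+\p^nS(y',u')\big)\\
&+\int\Lambda^2\p^Nu\,\Big([\p^n,\A y]y''-(\A y')\p^Ny-\p^n\big(2uu''+u'^2-(\ep\T u')^2\big)\Big).
\end{split}
\end{equation}

\subsection*{The KdV terms}
Write $I_N(f)=\|\p^Nf\|_0^2+H(f)$ and $H=\sum_{d\ge3}H_d$, where $H_d$ has degree $d$. By translation invariance, $f'\nabla H(f)=\p A(f)$ for a differential polynomial $A=\sum_{d\ge3}A_d$. Both $H_d$ and $A_d$ carry $2N+4-2d$ derivatives. A dot over a form will denote its derivative along the linear flow $\p_\tau f_\pm=\mp\Omega f_\pm$.

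\begin{lemma}\label{kdvterms}
We have $\displaystyle\frac d{d\tau}\Big(H(r_\pm)+\tfrac54\mu\int r_\mp A(r_\pm)\Big)=\dot H_3(r_\pm)+O(\mu^2)$.
\end{lemma}

\begin{proof}
By reflection it suffices to treat $r=r_+$. Put $l=r_-$. From \eqref{conf}, Lemma \ref{coef} and Fact \ref{comm}(d), we have $r_\tau+\Omega r=-2\mu ur'+\frac\mu2y\Omega r+O_{N-2}(\mu^2)$. That is,
\begin{equation}\label{req}
r_\tau=-\Omega r-\tfrac32\mu rr'+\tfrac52\mu lr'+\tfrac\mu2y(\Omega-\p)r+O_{N-2}(\mu^2).
\end{equation}
The gradient $\nabla H_3(r)$ is bounded in $H^{2-N}$, and $\nabla H_d(r)$ is bounded in $H^{4-N}$ for $d\ge4$. So the remainder in \eqref{req} contributes $O(\mu^2)$.

For $d\ge4$, replacing $\Omega$ by $\p+\frac\mu6\p^3$ in $\int\nabla H_d(r)\,\Omega r$ costs $O(\mu^2)$, by Fact \ref{multi} with $j=4$. After this replacement, the terms of degree at least four produced by $-\Omega r-\frac32\mu rr'$ cancel, because KdV conserves $I_N$. What is left is $\dot H_3(r)$.

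Next, $\Omega-\p=\mu\p^3m(\ep D)$, where $m(k)=(1-\lambda(k))/k^2$ is even and bounded and $km(k)$ is Lipschitz. Thus the fourth term in \eqref{req} is $O_{N-3}(\mu^2)$. The only monomial of $\nabla H(r)$ which need not be bounded in $H^{3-N}$ is $r\p^{2N-2}r$. Up to $O(\mu^2)$ it contributes a multiple of
\[
\mu^2\int ry\,\p^Nr\;\p m(\ep D)\p^Nr.
\]
This is $O(\mu^2)$ by Fact \ref{comm}(a), since $\p m(\ep D)$ is skew.

The third term in \eqref{req} contributes $\frac52\mu\int l\,\p A(r)$. It remains to show that
\[
\frac d{d\tau}\int lA(r)=-2\int l\,\p A(r)+O(\mu).
\]
The main term arises from $l_\tau=l'$, $r_\tau=-r'$. We have $(\p_\tau\pm\Omega)r_\pm=O_{N-1}(\mu)$, so the nonlinear terms contribute $O(\mu)$. The effect of $\Omega-\p$ on the terms with $d\ge4$ is $O(\mu)$, because at most $2N-1$ derivatives occur.

For $d=3$ there are two cases. If the two largest frequencies both belong to $r$, we use Fact \ref{multi} with $j=2$. Otherwise one of them belongs to $l$. The symmetric symbol of $f'\nabla H_3(f)$ vanishes at $(\xi,0,0)$, and hence so does that of $A_3$. In this case the symbol of $A_3$ is therefore $O(|\xi_{(1)}|^{2N-3}|\xi_{(3)}|)$. It absorbs the factor $\mu|\xi_{(1)}|^3$ from $\Omega-\p$, and Fact \ref{multi} applies again.
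\end{proof}

\subsection*{The cubic correction}
By scaling, \eqref{C} has the form
\[
\cC(f_+,f_-)=\sum_{\sigma\in\{\pm\}^3}\int_{\xi_1+\xi_2+\xi_3=0}\ep^{-2N-1}m_\sigma(\ep\xi)\prod_{j=1}^3\widehat{f_{\sigma_j}}(\xi_j),
\]
where $m_\sigma(k)$ does not depend on $\ep$. We take it symmetric under permutations of the pairs $(\sigma_j,k_j)$. Along the linear flow such a symbol is multiplied by $-i\Phi_\sigma(\ep\xi)/\ep$, where $\Phi_\sigma(k)=\sum_j\sigma_j\omega(k_j)$. Let $s_\sigma^0$ be the symmetric symbol of $H_3$ if the three signs agree, and zero otherwise. It is homogeneous of degree $2N-2$. Put
\[
s_\sigma=\frac{m_\sigma}{i\Phi_\sigma}-s^0_\sigma.
\]

\begin{lemma}\label{symbol}
Label the frequencies so that $|k_1|$ is the smallest, and let $K=\max|k_j|$. Then
\[
|m_\sigma|\le C|k_1|\jp{k_1}^{1/2}K^{2N},\qquad|s_\sigma|\le C\jp{k_1}K^{2N}.
\]
If $|k_1|\le K/10$, then also
\[
|(\p_{k_2}-\p_{k_3})s_\sigma|\le C\jp{k_1}K^{2N-1},\qquad\text{and}\qquad\omega(K)|s_\sigma|\le C|k_1|\jp{k_1}K^{2N}\quad\text{if }\sigma_2\ne\sigma_3.
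\]
\end{lemma}
\begin{proof}See Section \ref{proofs}.\end{proof}

Let $\cQ$ be the cubic form with symbols $\ep^{-2N}s_\sigma(\ep\xi)$. By construction,
\begin{equation}\label{homol}
\mu\dot\cQ(f_+,f_-)=-\mu\,\cC(f_+,f_-)-\dot H_3(f_+)-\dot H_3(f_-).
\end{equation}
By Lemma \ref{symbol} and Fact \ref{multi}, $\cQ$ is bounded on $H^N$, and the forms on the right of \eqref{homol} have norm $O(\mu)$. We evaluate $\cQ$ on
\[
g_\pm=\chi(D)r_\pm+(1-\chi(D))\p^{-N}W_\pm,
\]
where $\chi\in C_c^\infty$ is even and equals $1$ near $0$. By \eqref{W}, we have $g_\pm=r_\pm+O_N(\mu)$ and $(\p_\tau\pm\Omega)g_\pm=O_{N-1}(\mu)$. Moreover $\p^Ng_\pm$ satisfies the evolution equation in \eqref{W}.

\begin{lemma}\label{quartic}
We have $\frac d{d\tau}\cQ(g_+,g_-)=\dot\cQ(r_+,r_-)+O(\mu)$.
\end{lemma}

\begin{proof}
Since $\dot\cQ$ is bounded on $H^N$, it suffices to show that the terms $(\p_\tau\pm\Omega)g_\pm$ contribute $O(\mu)$. We use a smooth partition of frequency space. Where all the $\jp{\xi_j}$ are comparable, the symbol is $O(\jp\xi^{2N+1})$. That part of the form is bounded on $H^{N-1}$, which suffices.

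Each remaining part is supported, after relabeling, in $\jp{\xi_1}\le|\xi_2|/20$. With $w_j=\p^Ng_{\sigma_j}$ it can be written as
\[
\int\widehat{g_{\sigma_1}}(\xi_1)\int(B_{\xi_1}w_2)\,w_3\,d\alpha\,d\xi_1,\qquad B_{\xi_1}=e^{i\xi_1\alpha}\varsigma(\xi_1,D),
\]
where $|\varsigma|+\jp{\xi_2}|\p_{\xi_2}\varsigma|\le C\jp{\xi_1}$ by Lemma \ref{symbol}. The contribution of the first factor is $O(\mu)$, and so is that of the remainder in \eqref{W}. We are left with the terms $\mu bw_j'+\sigma_j(c-1)\Omega w_j$ for $j=2,3$.

The operators $\mu b\p$ and $(c-1)\Omega$ are skew up to operators of norm $O(\mu)$ on $L^2$. By Fact \ref{comm}(b) and the Lipschitz continuity of $\omega$, their commutators with $B_{\xi_1}$ have norm $O(\mu\jp{\xi_1}^2)$. This disposes of the two transport terms, and of the other two when $\sigma_2=\sigma_3$. When $\sigma_2\neq\sigma_3$, the last estimate in Lemma \ref{symbol} shows that $\Omega B_{\xi_1}$ has norm $O(\jp{\xi_1}^2)$, and no cancellation is needed. Finally $\jp{\xi_1}^2\widehat{g_{\sigma_1}}$ is bounded in $L^1$.
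\end{proof}

\begin{proof}[Proof of Proposition \ref{modified} and Theorem \ref{life}]
Take
\[
E=E_0+\sum_\pm\Big(H(r_\pm)+\tfrac54\mu\int r_\mp A(r_\pm)\Big)+\mu\,\cQ(g_+,g_-).
\]
The proposition follows from \eqref{W}, \eqref{E0}, \eqref{homol} and Lemmas \ref{kdvterms} and \ref{quartic}.

The energy \eqref{energy} equals $2\|r_+\|_0^2+2\|r_-\|_0^2+O(\mu)$. Combine this with the proposition and \eqref{coerc}. As long as \eqref{boot} holds and $C(M)(\mu+\mu^2\tau)\le1$, we get $\|y\|_N+\|\Lambda u\|_N\le C_0$, where $C_0$ depends only on $C_I$ and $N$. Choose $M=2C_0$, and then $\ep_0$ and $T_0$ small. A continuity argument completes the proof.
\end{proof}

\section{The derivation}\label{derivation}

We now assume the hypotheses of Theorem \ref{main} and transform the true solution. From here on, derivatives and multipliers act in the variable $\beta$, and numerical subscripts on $r$ and $l$ denote derivatives. By Theorem \ref{life}, $y$ is bounded in $H^{20}$ and $u$ in $H^{19}$. Each statement about the right moving wave has a mirror image under $(\beta,u)\mapsto(-\beta,-u)$, which we use freely.

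Proposition \ref{linear} treats integrable errors more favorably than square integrable ones, so we keep them apart. We write $\mathcal E_k$ for any function $\mu^3f_1+\mu^4f_2$ with $f_1$ bounded in $W^{k,1}\cap H^k$ and $f_2$ bounded in $H^k$. A product of two or more functions bounded in $H^k$ is an admissible $f_1$. Also, $\Lambda$ is bounded on $L^1$ and
\begin{equation}\label{L1}
\|(\Lambda-1-\tfrac\mu6\p^2)f\|_{L^1}\le C\mu^2\|\p^4f\|_{L^1},
\end{equation}
because smooth symbols of negative order have integrable kernels.

In \eqref{CR}, expand the multipliers in powers of $\p_\alpha=J\p_\beta$. This gives $J=1+\mu y-\frac{\mu^2}3y''+O_{16}(\mu^3)$ and
\begin{align*}
-v&=\big(\p_\alpha+\tfrac\mu3\p_\alpha^3+\tfrac{2\mu^2}{15}\p_\alpha^5+\tfrac{17\mu^3}{315}\p_\alpha^7\big)u+O_{10}(\mu^4)\\
&=\T u+\mu yu'+\mu^2(yu'')'+\mathcal E_{10}.
\end{align*}
Lemma \ref{coef} and formula \eqref{aeq} in its proof give $aJ=1+\mu^2y''+O_{16}(\mu^3)$. Hence
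\begin{equation}\label{bous}
y_\tau+\big(\Lambda^2u+\mu yu+\mu^2yu''\big)'=\mathcal E_{10},\qquad u_\tau+\big(y+\tfrac\mu2u^2+\tfrac{\mu^2}2y'^2\big)'=\mathcal E_{10}.
\end{equation}
We diagonalize the linear part exactly by redefining
\[
r=\tfrac12(y+\Lambda u),\qquad l=\tfrac12(y-\Lambda u).
\]
Then
\begin{equation}\label{yu}
y=r+l,\qquad u=(1-\tfrac\mu6\p^2)(r-l)+O_{15}(\mu^2).
\end{equation}
Let $[l]$ stand for a differential polynomial in which each monomial contains $l$ or a derivative of $l$. From \eqref{bous},
\begin{equation}\label{r}
r_\tau+\Omega r+\mu\big(\tfrac34r^2-\tfrac12rl-\tfrac14l^2\big)'+\mu^2\big(\tfrac5{12}rr_2+\tfrac13r_1^2+[l]\big)'=\mathcal E_{10},
\end{equation}
where $[l]$ is quadratic with two derivatives.

The usual normal form contains the terms $r_1\p^{-1}r$ and $r_1\p^{-1}l$. We have no uniform bound on these primitives, so we realize the terms by an exact change of coordinate. Conservation of mass and Bernoulli's law say that $y$ and $\phi_\beta=u+\mu^2vy'$ are exactly conserved densities. Their fluxes are
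\[
\Lambda_\alpha^2\phi_\alpha=u+\mu(yu+\tfrac13u'')+O_{15}(\mu^2)\qquad\text{and}\qquad y+\tfrac\mu2u^2-\tfrac{\mu^2}2v^2+\mu^3uvy',
\]
where $\Lambda_\alpha$ acts in $\alpha$. Let $\Pi_r,\Pi_l$ be the potentials of the conservation laws for $\frac12(y+\phi_\beta)$ and $\frac12(y-\phi_\beta)$, normalized to vanish at $\beta=\tau=0$. With $\D=\p_\tau+\p_\beta$ we find
\begin{equation}\label{Pi}
\begin{split}
\Pi_r'&=r+O_{15}(\mu),\qquad\D\Pi_r=-\mu\big(\tfrac16r_2-\tfrac16l_2+\tfrac34r^2-\tfrac12rl-\tfrac14l^2\big)+O_{15}(\mu^2),\\
\Pi_l'&=l+O_{15}(\mu),\qquad\D\Pi_l=2l-\mu\big(\tfrac14r^2+\tfrac12rl-\tfrac34l^2\big)+O_{15}(\mu^2).
\end{split}
\end{equation}
The densities $\Pi_r',\Pi_l'$ are bounded in $H^{18}$, and at $\tau=0$ also in $L^1$. The first line and its mirror image give $|\Pi_r|+|\Pi_l|\le C(1+T)$.

Define
\begin{equation}\label{w}
\begin{split}
X&=\beta-\tau+\mu\Pi,\qquad\Pi=\tfrac34\Pi_r+\tfrac14\Pi_l,\\
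w&=r-\mu\big(\tfrac{17}8r^2+\tfrac23r_2+\tfrac14rl+\tfrac18l^2\big)+\mu^2\big(\gamma_1ll_2+\gamma_2l_1^2+\gamma_3l^3+\gamma_4lr_2\big).
\end{split}
\end{equation}
Since $X_\beta=1+O_{18}(\mu)$, we may write $w(\beta,\tau)=\tr(X,T)$, and $\tr$ is bounded in $H^{17}$.

\begin{proposition}\label{normal}
There are absolute constants $\gamma_0,\dots,\gamma_4$ and $c_7$ such that, in the variables $(X,T)$,
\begin{equation}\label{nf}
\tr_T+\tfrac16\K_3(\tr)+\tfrac{19}{360}\mu\K_5(\tr)+c_7\mu^2\K_7(\tr)=\mu\mathcal M+\mu^{-1}\mathcal E_8.
\end{equation}
Here $\mathcal M=\gamma_0(l\tr_{XXX}-\frac{13}2l_X\tr_{XX})+\mathcal M_1$, and $\mathcal M_1$ is a linear combination of
\[
l_{XX}\tr_X,\quad l_{XXX}\tr,\quad l\tr\tr_X,\quad l_X\tr^2,\quad l^2\tr_X,\quad ll_X\tr.
\]
Moreover $\|\tr(\cdot,0)-U_0\|_{W^{5,1}}\le C\mu^2$.
\end{proposition}

\begin{proof}
We have $\p_X=(1+\mu\Pi')^{-1}\p_\beta$ and
\[
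\mu\big(\tr_T+\tfrac16\K_3(\tr)\big)=\D w-\mu(\D\Pi)\p_Xw+\mu\big(\tfrac16\p_X^3w+\tfrac32w\p_Xw\big).
\]
Expand the three terms on the right using \eqref{r}, its mirror image and \eqref{Pi}. In particular $\D l=2l_1-\frac\mu2rr_1+\mu[l]+O(\mu^2)$. There is no term of order zero. The coefficients of $\mu$ are
\[
-\tfrac16\K_3(r)+\tfrac12lr_1,\qquad-\tfrac12lr_1,\qquad\tfrac16\K_3(r),
\]
and their sum vanishes.

Give $r$ and $l$ weight two and each derivative weight one. The monomials at order $\mu^2$ have weight seven. Those without $l$ have the following coefficients:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|cccc}
&r_5&rr_3&r_1r_2&r^2r_1\\\hline
\text{first term}&\frac7{120}&\frac{31}{24}&\frac{23}{12}&\frac{13}2\\
\text{second term}&0&0&\frac18&\frac58\\
\text{third term}&-\frac19&-\frac{25}{12}&-\frac{29}8&-\frac{171}{16}\\\hline
\text{sum}&-\frac{19}{360}&-\frac{19}{24}&-\frac{19}{12}&-\frac{57}{16}
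\end{array}
\]
The sum is $-\frac{19}{360}\K_5(r)$.

No term is linear in $l$, because the linear part is diagonal. The monomials in $l$ alone are thus $ll_3$, $l_1l_2$ and $l^2l_1$. The constants $\gamma_1,\gamma_2,\gamma_3$ contribute $2(\gamma_1ll_2+\gamma_2l_1^2+\gamma_3l^3)'$, and we choose them to cancel these monomials. The constant $\gamma_4$ contributes $2\gamma_4l_1r_2$, and we choose it to give the mixed terms the stated form. In all terms of order $\mu^2$ we may replace $r$ and $\p_\beta$ by $\tr$ and $\p_X$, at the cost of $\mathcal E_8$ and linear terms.

It remains to account for the linear terms and the remainders. Let $c_7$ be the coefficient of $\mu^3\p^7$ in $\Omega$. The part of $\mu$ times the left side of \eqref{nf} which is linear in $(r,l)$ is exactly
\[
\big(-\Omega+\p+\tfrac\mu6\p^3+\tfrac{19}{360}\mu^2\p^5+c_7\mu^3\p^7\big)\big(r-\tfrac23\mu r_2\big)=O_8(\mu^4).
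\]
The remainder in \eqref{r} is differentiated at most twice. Every other remainder is $\mu^3$ times a product of at least two functions bounded in $H^8$. This proves \eqref{nf}.

At $\tau=0$ the data are bounded in $W^{12,1}$. By \eqref{L1}, $r=\bar U_0+\frac\mu{12}(\bar U_0-\bar V_0)''+O(\mu^2)$ in $W^{8,1}$. Also $\Pi=\int_0^\beta(\frac34\bar U_0+\frac14\bar V_0)+O(\mu^2)$ in $W^{8,\infty}$. Inserting this in \eqref{w} and using Taylor's formula gives \eqref{U0} up to $O(\mu^2)$ in $W^{5,1}$.
\end{proof}

The term $\mathcal M$ is small on average, because the two wave trains separate.

\begin{lemma}\label{separation}
For $0\le\tau\le T_0\mu^{-2}$ we have $\displaystyle\int_0^\tau\big(\|\mathcal M\|_{W^{5,1}}+\|rl\|_{L^\infty}\big)d\tau'\le C(1+T)$.
\end{lemma}
\begin{proof}See Section \ref{proofs}.\end{proof}

\section{The error estimates}\label{errors}

\begin{proof}[Proof of Theorem \ref{main}]
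Fix $T\le T_0/\mu$ and put $\delta=\mu(1+T)\le2$. Let $\cF$ be the flow of the first equation in \eqref{KdV}. We use the nonlinear variation of constants formula. For $0\le s\le T$ let
\[
Y(s)=\cF_{T-s}\,\tr(s).
\]
These functions are bounded in $H^{17}$. The derivative $\p_sY$ is the image of $\tr_T+\frac16\K_3(\tr)$ under the linearization of $\cF_{T-s}$ at $\tr(s)$. Since the flows commute, this linearization maps $\K_j(\tr(s))$ to $\K_j(Y(s))$. We apply Proposition \ref{linear} to the right side of \eqref{nf}. By Lemma \ref{separation}, $\int_0^T\|\mathcal M\|_{W^{5,1}}ds\le C\delta$. Hence
\begin{equation}\label{alek}
\Big\|Y(s)-Y(0)+\tfrac{19}{360}\mu\int_0^s\K_5(Y)\Big\|_1\le C\big(\mu^2T+(1+T)(\mu\delta+\mu^2T)+(1+T)^2\mu^3T\big)\le C\delta^2.
\end{equation}
The function inside the norm is bounded in $H^{12}$, so by interpolation it is $O_6(\delta)$. Theorem \ref{lip} and Proposition \ref{normal} give $Y(0)-U(T)=O_1(\delta^2)$, and this too is $O_6(\delta)$. Thus $Y(s)=U(T)+O_6(\delta)$ for all $s$. Inserting this in the integral in \eqref{alek}, we obtain
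\begin{equation}\label{rt}
\tr=U-\tfrac{19}{360}\mu T\K_5(U)+O_1(\delta^2),\qquad\tr=U+O_6(\delta).
\end{equation}

We now return to the variable $\beta$. Since $|\mu\Pi|\le C\delta$, we have $r=U(\beta_-,T)+O_5(\delta)$, and likewise $l=V(\beta_+,T)+O_5(\delta)$. By \eqref{Pi}, uniformly in $\beta$,
\[
\D(\Pi_r-\cU)=\mu\big(\tfrac16l_2+\tfrac14l^2+\tfrac12rl\big)+O(\mu\delta).
\]
Because $l_\tau=l_1+O_2(\mu)$, we have $2l_2=\D l_1+O(\mu)$ and $2l^2=\D\int_{-\infty}^\beta l^2+O(\mu)$. The term $rl$ is controlled by Lemma \ref{separation}. Initially $\Pi_r-\cU=O(\mu)$. Integrating along the lines on which $\beta_-$ is constant, and recalling that $(\Pi_r-\cU)'=O(\delta)$, we get
\[
\|\Pi_r-\cU\|_{W^{1,\infty}}+\|\Pi_l-\cV\|_{W^{1,\infty}}\le C\mu(1+T)^2.
\]
The bound on the second term is the mirror image of the bound on the first. Taylor's formula in $X=\beta_-+\mu\Pi$, together with \eqref{w} and \eqref{rt}, now gives
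\[
r=U+\mu\Big(\tfrac{17}8U^2+\tfrac23U''+\tfrac14UV+\tfrac18V^2+U'(\tfrac34\cU+\tfrac14\cV)-\tfrac{19}{360}T\K_5(U)\Big)+O_1(\delta^2).
\]
Substituting this and its mirror image in \eqref{yu} and comparing with \eqref{psi}, we find
\begin{equation}\label{s2}
(y,u)=\mu^{-1}(\psi^y,\psi^u)+O_1(\delta^2).
\end{equation}
The correction terms here are $O_1(\delta)$. Since $\|U_0-\bar U_0\|_{W^{5,1}}\le C\mu$, Theorem \ref{lip} gives $U=\bar U+O_1(\delta)$, and similarly for $V$. Therefore
\begin{equation}\label{s1}
(y,u)=(\bar U+\bar V,\bar U-\bar V)+O_1(\delta).
\end{equation}

Finally we undo the scaling. Let $\mathcal R$ be the remainder in \eqref{s2} or \eqref{s1}. It is bounded in $H^{N-7}$, because $U$ and $V$ are bounded in $H^{N-2}$. In the original variables,
\[
\|\ep^2\mathcal R(\ep\,\cdot)\|_{N-7}\le C\ep^{3/2}\big(\|\mathcal R\|_0+\ep^{N-7}\|\mathcal R\|_{N-7}\big),\qquad\|\ep^2\mathcal R\|_{L^\infty}\le\ep^2\|\mathcal R\|_1.
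\]
Since $\ep^{N-7}\le\delta^2$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $Q_A(\beta)=A\sech^2(\sqrt{3A}\,\beta/2)$. This is the KdV soliton of speed $A/2$. Put $Q=Q_1$. Then $\bar U=Q(\cdot-T/2)$, $\bar V=0$, $V_0=O(\mu)$ and
\[
U_0=Q-\mu\Big(\tfrac{17}8Q^2+\tfrac7{12}Q''+\tfrac34Q'\int_0^\beta Q\Big).
\]
One checks that $\int Q^3=\frac45\int Q^2$, $\int Q'^2=\frac35\int Q^2$ and $\K_5(Q)=9Q'$. It follows that $\|U_0\|_0^2=(1-\frac{21}{10}\mu+O(\mu^2))\|Q\|_0^2$.

We use the asymptotic stability theorem of Pego and Weinstein \cite{PW}. For a perturbation of $Q$ which is $O(\mu)$ both in $H^1$ and in an exponentially weighted $H^1$ space, it provides $A=1+O(\mu)$ and $\gamma=O(\mu)$ such that $U(\cdot+AT/2+\gamma,T)-Q_A$ is $O_1(\mu)$ for all $T\ge0$ and tends to zero locally as $T\to\infty$. Conservation of the $L^2$ norm then gives $\|U_0\|_0^2=A^{3/2}\|Q\|_0^2+O(\mu^2)$. Hence $A=1-\frac75\mu+O(\mu^2)$.

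The function $\cU(T)-\cU(0)$ is $O(T)$ in $L^2$, and its derivative is bounded in $L^2$. So $\cU=O(1+\sqrt T)$ uniformly, and the same holds for $\cV$. Take $T=\vartheta/\mu$ and use the variable $\beta_--T/2$. As $\mu\to0$, both $\mu^{-1}\psi^y$ and $\mu^{-1}\psi^u$ converge in $L^2$ to
\[
Q^\vartheta=\big(Q-\tfrac{19}{40}\vartheta Q'\big)\big(\cdot+\tfrac7{10}\vartheta\big)=Q+\tfrac9{40}\vartheta Q'+O_0(\vartheta^2).
\]
Together with \eqref{s2}, this gives the lower bound for \eqref{est1}. By conservation of \eqref{energy}, $\|y\|_0^2+\|u\|_0^2\to2\|Q\|_0^2$. On the other hand $\|Q^\vartheta\|_0^2=\|Q\|_0^2+(\frac{19}{40}\vartheta)^2\|Q'\|_0^2$. The triangle inequality gives the lower bound for \eqref{est2}.
\end{proof}

\section{Assorted proofs}\label{proofs}

\begin{proof}[Proof of Lemma \ref{coef}]
We work in the variable $\alpha$. Differentiate $D_\tau\beta=\mu u$ and use \eqref{CR}, \eqref{conf} and $L\T=\p$. This gives
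\begin{equation}\label{beq}
b'=2u'+\mu\big([L,b]y'-b'Ly\big).
\end{equation}
The symbol of $L$ is uniformly Lipschitz. By Fact \ref{comm}(a) the last term is $O_{N-2}(\mu\|b'\|_{N-2})$, which proves the estimate for $b'$. Write $L=1+\p L_1$; the symbol of $L_1$ is also uniformly Lipschitz. Then $[L,b]y'-b'Ly=\p[L_1,b]y'-b'y$. A time dependent translation of $\alpha$ adds an arbitrary function of time to $b$. So we may take
\[
b=2u+\mu[L_1,b]y'-\mu\int_{-\infty}^\alpha b'y,
\]
and the $L^\infty$ bound follows.

Commuting $D_\tau$ with $\T$ in the definition of $a$ gives
\begin{equation}\label{aeq}
aJ=1+\mu^2\T(ay')-\mu^3[b,\T]u'.
\end{equation}
With $a=1-\mu\tilde a$, this reads
\[
\tilde a=\A y-\mu\tilde aLy+\mu^2\T(\tilde ay')+\mu^2[b,\T]u'.
\]
Both $\A y$ and $Ly$ are bounded in $H^{N-1}$. Fact \ref{comm}(b), applied to $\ep\T$, now gives $\tilde a=\A y+O_{N-1}(\mu)$. By \eqref{conf}, $y_\tau=-\T u+O_{N-2}(\mu)$ and $u_\tau=O_{N-2}(1)$. Differentiating \eqref{beq} in time bounds $b_\tau'$ in $H^{N-4}$. Differentiating the equation for $\tilde a$ then gives the formula for $a_\tau$.

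The formulas for $\theta$ and $p$ follow from $z'=1+O_{N-1}(\mu)$ and Fact \ref{comm}(c). By definition, $u'=Jp-\mu^2y'\tilde p$ and $v'=J\tilde p+\mu y'p$. Insert these in $v'=-\T u'$ and put $e=\tilde p+\T p$. We get
\[
Je-\mu^2\T(y'e)=-\mu[\T,Ly]p-\mu S(y',p).
\]
If $\zeta$ is the frequency of $g$ and $\xi$ is the output frequency, the symbol of $S(f,g)$ is
\[
1-\tanh\ep\xi\tanh\ep\zeta=\frac{\tanh\ep\xi-\tanh\ep\zeta}{\tanh\ep(\xi-\zeta)}.
\]
This identity shows that $[\T,Ly]p=S(y',p)$. The symbol is bounded, and it is $O(e^{-\ep|\zeta|})$ when $|\xi-\zeta|\le|\zeta|/2$. Hence $\|S(f,g)\|_{N-1}\le C\|f\|_{N-1}\|\Lambda g\|_{N-1}$, and $e=-2\mu S(y',u')+O_{N-1}(\mu^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{symbol}]
Write $\p_*=\p_{k_2}-\p_{k_3}$. Set $\ep=1$ in \eqref{C}. In the term containing $S$, move $\p^n$ onto $\p^Ny$; expand the other terms by Leibniz' rule. Each resulting symbol is a product of three smooth symbols of one variable. At high frequency $u$, $\A$, $\T$ and $\Lambda^2$ count as operators of orders $\frac12$, $1$, $0$ and $-1$. By inspection, the three orders sum to at most $2N+\frac32$. Apart from two exceptions, the factor carrying $k_1$ vanishes at zero and the other two orders sum to at most $2N$. Such products satisfy
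\begin{equation}\label{mbound}
|m|+K|\p_*m|\le C|k_1|\jp{k_1}^{1/2}K^{2N}\qquad\text{for }K\ge1,\ |k_1|\le K/10.
\end{equation}

The first exception is the term with $S(y',u')$, when $k_1$ belongs to $y'$. Then the factor $1+\tanh k_2\tanh k_3$ is exponentially small, and \eqref{mbound} holds. The second is $\int u\,\Lambda^2\p^Nu\,\p^{N+1}u$, when $k_1$ belongs to the undifferentiated $u$. After symmetrization in the last two factors, its symbol is a multiple of
\[
\frac{(k_2k_3)^N}{\lambda(k_1)\lambda(k_2)\lambda(k_3)}\big(\lambda(k_2)^2k_3+\lambda(k_3)^2k_2\big).
\]
The last factor vanishes at $k_1=0$. It is $O(|k_1|/K)$, and its $\p_*$ derivative is $O(|k_1|/K^2)$. So \eqref{mbound} holds for $m_\sigma$. We also see that $m_\sigma$ is smooth and odd, vanishes on the three lines $k_j=0$, and is $O(K^{2N+1})$ at the origin. This proves the bound on $m_\sigma$.

Up to symmetry there are two resonance functions. First,
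\begin{equation}\label{res}
\Phi_{+++}=\sum_jk_j\big(\lambda(k_j)-\lambda(K)\big),
\end{equation}
and the nonzero terms of this sum have the same sign. Second, for frequencies in any order,
\[
|\Phi_{++-}|=|\omega(k_1)+\omega(k_2)+\omega(k_1+k_2)|\ge|\omega(k_3)|,
\]
because $\omega(k_1)+\omega(k_2)$ has the sign of $k_1+k_2$.

\emph{The case $K\le1$.} The function $\Phi_{++-}/k_3$ is smooth and does not vanish. So for unequal signs $s_\sigma$ is smooth and vanishes to order $2N$ at the origin. The function $\Phi_{+++}/(k_1k_2k_3)$ is also smooth and does not vanish. Off the lines $k_j=0$ this follows from \eqref{res}. On them it follows from $\omega'(k)<1$ for $k\neq0$, and at the origin its value is $-\frac12$. Therefore $m_{+++}/(i\Phi_{+++})$ is smooth and even. It is the sum of a homogeneous polynomial of degree $2N-2$ and a smooth function vanishing to order $2N$.

To identify the polynomial, let $\ep\to0$ in \eqref{C} with $y=u=f$. The result is
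\[
-3\int\p^Nf\,\p^N(ff'),
\]
which is the derivative of $\|\p^Nf\|_0^2$ along $f_T=-\frac32ff'$. The polynomial is thus the symbol of the unique cubic form whose derivative along $f_T=-\frac16f'''$ cancels this expression. Since KdV conserves $I_N$, that form is $H_3$. The same holds for three minus signs, by reflection. This proves the bounds on $s_\sigma$ and $\p_*s_\sigma$ for $K\le1$.

\emph{The case $K\ge1$.} The polynomial $s^0_\sigma$ satisfies the required bounds. If $|k_1|\ge K/10$, the formulas above give $|\Phi_\sigma|\ge cK^{1/2}$, and so $|s_\sigma|\le CK^{2N+1}$. Suppose next that $|k_1|\le K/10$ and $\sigma_2=\sigma_3$. The ratio $\omega'/\lambda$ is less than $1$ away from zero and tends to $\frac12$ at infinity. Hence, for some $c>0$,
\[
|\omega(k_2)+\omega(k_3)|\le(1-c)|k_1|\lambda(k_1).
\]
It follows that $|\Phi_\sigma|\ge c|\omega(k_1)|$, while $|\p_*\Phi_\sigma|\le C|k_1|K^{-3/2}\le C|\Phi_\sigma|/K$. If instead $\sigma_2\ne\sigma_3$, then $|\Phi_\sigma|\ge\omega(K)$ and $|\p_*\Phi_\sigma|\le CK^{-1/2}$. In both cases \eqref{mbound} gives the bounds on $s_\sigma$ and $\p_*s_\sigma$.

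Finally, when $\sigma_2\neq\sigma_3$ and $|k_1|\le K/10$, the inequality $|\Phi_\sigma|\ge\omega(K)$ holds for all $K$. This gives the last estimate of the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{separation}]
Let $\chi=\chi_0(X/R)$ with $R\ge1$, where $\chi_0\ge0$ is smooth, vanishes on $[-\frac14,\frac14]$ and equals $1$ outside $[-\frac12,\frac12]$. By Fact \ref{hier}, for a large constant $B$,
\[
E(T)=\sum_{k=0}^8B^{8-k}\int\chi^2\rho_k(\tr)\,dX\quad\text{is comparable to}\quad\sum_{k=0}^8\|\chi\p_X^k\tr\|_0^2.
\]
We claim that
\begin{equation}\label{tail}
\frac{dE}{dT}\le C\big(\mu E+R^{-1}\sqrt E+R^{-2}+\mu^2\sqrt E\big).
\end{equation}
In \eqref{nf}, the terms $\mu^2\K_7$ and $\mu^{-1}\mathcal E_8$ are $O_8(\mu^2)$. They account for the last term.

The fields $\K_3$ and $\K_5$ produce integrals of $(\chi^2)'$ against fluxes. Each monomial in these fluxes has at least two factors and at most $20$ derivatives. Integrate by parts until one factor has order at most $8$. Since $|(\chi^2)^{(j)}|\le C(\chi R^{-1}+R^{-2})$ for $j\ge1$, the result is at most $C(R^{-1}\sqrt E+R^{-2})$. The same argument applies below whenever a derivative falls on $\chi^2$.

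The monomials produced by $\mu\mathcal M$ contain at least two factors of $\tr$, and we regard the factors of $l$ as bounded coefficients. If the factors of $\tr$ carry at most $17$ derivatives in total, integration by parts reduces each of them to order at most $8$. Such a term contributes $O(\mu E)$. The only other terms come from $(\p_X^8\tr)^2$. With $h=\p_X^8\tr$, they are a multiple of
\[
\mu\int\chi^2h\big(lh'''+(8-\tfrac{13}2)l'h''\big)=\frac\mu4\int(\chi^2l)'''h^2-\frac{3\mu}2\int(\chi^2)'l\,hh'',
\]
which is acceptable. This cancellation is the reason for the choice of $\gamma_4$. The claim is proved.

Since $\tr(0)=\bar U_0+O_8(\mu)$ and $\bar U_0\in H^8(2)$, we have $\sqrt{E(0)}\le C(R^{-2}+\mu)$. For $\mu T\le1$, \eqref{tail} gives
\[
\sqrt{E(T)}\le C\big(R^{-2}+\mu+(T+\sqrt T)R^{-1}\big).
\]
For a given $\tau$ choose $R=1+\tau$. Since $r=w+O_8(\mu)$, the $H^8$ norm of $r$ on the set $|X|\ge(1+\tau)/2$ is at most $Cm(\tau)$, where
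\[
m(\tau)=(1+\tau)^{-2}+\mu^{1/2}(1+\tau)^{-1/2}+\mu.
\]
Now $|X-(\beta-\tau)|\le C$. So for $\tau$ larger than a fixed constant, this set contains the half line $\beta\le0$. By reflection, $l$ obeys the same bound on $\beta\ge0$. Each monomial of $\mathcal M$ contains both $\tr$ and $l$ and has at most three derivatives. Therefore
\[
\|\mathcal M\|_{W^{5,1}}+\|rl\|_{L^\infty}\le Cm(\tau).
\]
For bounded $\tau$ this inequality is trivial. Finally $\int_0^\tau m\le1+2\sqrt T+T$.
\end{proof}

\end{document}
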